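\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\bdd}{\partial}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathbb F}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Which moves are needed for uniqueness in Haken's Theorem?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freedman and Scharlemann proved that two isotopic systems of disks and spheres, each meeting a Heegaard surface $T$ as in Haken's theorem, differ by bubble moves and eyeglass twists. We sharpen this in two directions.
\begin{itemize}
\item After a single stabilization of $T$, the eyeglass twists can be dropped. The extra stabilization cannot be omitted, even when $T$ is stabilized already.
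\item If $T$ is the sum of two strongly irreducible splittings, the sequence of twists is itself unique, once consecutive twists of the same type are grouped together. Twists of bounded length suffice if and only if one summand has genus one.
\end{itemize}
As a consequence, the Goeritz group of a Heegaard splitting need not be finitely generated.
\end{abstract}

\maketitle

A Heegaard surface in a closed orientable reducible $3$-manifold meets some essential sphere in just one circle. This is Haken's theorem \cite{Ha}. Casson and Gordon \cite{CG} extended it to disks, and Scharlemann \cite{Sc1} showed that the isotopy class of the spheres and disks can be prescribed in advance; see also \cite{HS}, \cite{Ta}. The resulting position, called an alignment, is far from unique. Freedman and Scharlemann \cite{FS2} described two ways of changing it, bubble moves and eyeglass twists, and proved that together these account for all the ambiguity.

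Their theorem supplies a sequence of moves but says nothing about its form. Are both kinds of move needed? The bridge of an eyeglass may cross the given spheres many times; can the number of crossings be bounded? How far is the sequence determined by its two ends? Splittings of low genus give some hints.
\bigskip

{\bf Example:} A genus two splitting of a sum of two lens spaces has no bubbles, so only twists are available. Cho and Koda \cite{CK} showed that its Haken spheres form a contractible complex and that its Goeritz group is finitely presented.
\bigskip

{\bf Example:} For a genus three splitting of the same manifold, Chen and Zou \cite{CZ} reduced long bridges to bridges that cross once, and went on to show that the Goeritz group is finitely generated. They asked whether finite generation always passes from two splittings to their sum.
\bigskip

We will see that the contractibility in the first example persists in every genus, in the form of a tree, when the two summands are strongly irreducible. The finiteness in the two examples does not persist.

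\section{Background and results}

Let $M=A\cup_T B$ be a Heegaard splitting of a compact orientable $3$-manifold. An {\em automorphism} is an orientation-preserving diffeomorphism of $M$ that preserves $A$ and $B$. The group $\G=\G(M,T)$ of isotopy classes of automorphisms is the {\em Goeritz group}. The next three definitions follow \cite{FS2}.

\begin{defin}
A {\em disk/sphere set} $E$ is a properly embedded union of finitely many essential disks and spheres. It is {\em aligned} with $T$ if each component meets $T$ transversally in at most one circle, and the disks and annuli into which $T$ cuts $E$ are respectively essential and vertical in $A$ or $B$. An isotopy through aligned sets is an {\em equivalence}.
\end{defin}

We need no property of vertical annuli except that stabilizing $T$ away from $E$ preserves alignment.

\begin{defin}
A {\em bubble} is a regular neighborhood $\beta$ of two disks $z_A\subset A$, $z_B\subset B$ whose boundaries cross exactly once in $T$. If $\beta$ is disjoint from $E$, a {\em bubble move} tubes a component of $E$ to $\bdd\beta$ along an arc in $T$ whose interior misses $E\cup\beta$.
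\end{defin}

\begin{defin}
An {\em eyeglass} consists of disjoint essential disks $a\subset A$, $b\subset B$ with boundaries in $T$, the {\em lenses}, and an arc $\gamma\subset T$, the {\em bridge}, which joins $\bdd a$ to $\bdd b$ and is otherwise disjoint from them. It determines an automorphism $\eta(a,b,\gamma)$, supported in a ball neighborhood of the eyeglass and isotopic to the identity in $M$. This automorphism and its inverse are {\em eyeglass twists}. If the lenses miss $E$ we speak of a {\em twist at $E$}, and we call $|\gamma\cap E|$ its {\em length}.
\end{defin}

A neighborhood of $\bdd a\cup\gamma\cup\bdd b$ in $T$ is a pair of pants, with two boundary circles parallel to $\bdd a$ and $\bdd b$. If $\Delta$ is the third, and $\tau$ denotes a Dehn twist, then by \cite[Lemma 2.5]{Zu}
\begin{equation}\label{eq:dehn}
\eta(a,b,\gamma)|T=\tau_\Delta\,\tau_{a}^{-1}\tau_{b}^{-1}.
\end{equation}

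\begin{thm}[Freedman--Scharlemann \cite{FS2}]\label{thm:FS}
Let $E_0,E_1$ be properly isotopic disk/sphere sets, both aligned with $T$. Then $E_0$ can be carried to $E_1$ by a sequence of equivalences, bubble moves, and twists at the current set.
\end{thm}

Our first result has the same hypotheses and removes one of the moves.

\begin{thm}\label{thm:stable}
Let $E_0,E_1$ be as in Theorem \ref{thm:FS}, and let $T^+$ be obtained by stabilizing $T$ once, in a small ball disjoint from $E_0\cup E_1$. With respect to $T^+$, the sets $E_0$ and $E_1$ are related by equivalences and bubble moves alone.
\end{thm}

One would like to know that twists are superfluous whenever $T$ has a bubble at all. That is false.

\begin{thm}\label{thm:example}
There is a stabilized genus four splitting of a closed orientable $3$-manifold, with two isotopic aligned spheres, each disjoint from some bubble, that are not related by equivalences and bubble moves.
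\end{thm}

For the remaining results we turn to splittings with no bubbles. Recall that a splitting is {\em strongly irreducible} if every essential disk on one side meets every essential disk on the other.

\begin{ass}\label{ass:sum}
$(M,T)=(M_1,T_1)\#(M_2,T_2)$, where $M_i=A_i\cup_{T_i}B_i$ is a strongly irreducible splitting, of genus $g_i$, of a closed orientable manifold other than $S^3$.
\end{ass}

Then $M_i$ is irreducible by Haken's theorem, and $\pi_1M_i\ne1$ by the Poincar\'e conjecture. Every essential sphere in $M$ is isotopic to the summing sphere $E$. Call an aligned sphere, taken up to equivalence, a {\em Haken sphere}. Since handlebodies are irreducible, it is determined by the isotopy class of its circle in $T$. Its {\em side $i$} is the side whose fundamental group is conjugate to $\pi_1M_i$.

\begin{defin}
Consider a twist at a Haken sphere $F$, with neither lens boundary parallel to $F\cap T$. It has {\em type $+$} if $a$ lies on side $1$ and $b$ on side $2$, and {\em type $-$} if $a$ lies on side $2$ and $b$ on side $1$. Write $F\sim_\pm F'$ if a sequence of twists of type $\pm$ carries $F$ to $F'$.
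\end{defin}

A twist preserves its lenses, so its inverse is a twist of the same type at the image sphere. Hence $\sim_+$ and $\sim_-$ are equivalence relations.

\begin{thm}\label{thm:tree}
Under Assumption \ref{ass:sum}, any two Haken spheres $F,F'$ are joined by exactly one sequence $F=E_0,E_1,\dots,E_k=F'$ in which consecutive terms are distinct and are related alternately by $\sim_+$ and $\sim_-$, starting with either.
\end{thm}

\begin{thm}\label{thm:length}
Make Assumption \ref{ass:sum}.
\begin{enumerate}
\item If $\min(g_1,g_2)=1$, any two Haken spheres are related by twists of length one.
\item If $\min(g_1,g_2)\ge2$, then for every $n$ there are two Haken spheres that are not related by twists of length at most $n$.
\end{enumerate}
\end{thm}

Let $\G^0\subset\G$ be the subgroup, of index at most two, that preserves the numbering of the sides. Let $\G_E$ be the stabilizer of $E$ in $\G^0$, and let $\G_\pm$ be generated by $\G_E$ and the twists of type $\pm$ at $E$.

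\begin{thm}\label{thm:goeritz}
Under Assumption \ref{ass:sum}, $\G^0=\G_+*_{\G_E}\G_-$. Moreover:
\begin{enumerate}
\item If $\min(g_1,g_2)=1$ and both groups $\G(M_i,T_i)$ are finitely generated, then so is $\G$.
\item If $\min(g_1,g_2)\ge2$, no subgroup of $\G$ containing all eyeglass twists is finitely generated. In particular, neither $\G$ nor the kernel of its map to the mapping class group of $M$ is finitely generated.
\end{enumerate}
\end{thm}

Whether Goeritz groups are finitely generated is a question in \cite{Go}, recorded as open in \cite{El}. Iguchi \cite{Ig} has recently given a positive answer for $S^3$ by proving Powell's conjecture. Theorem \ref{thm:goeritz} gives counterexamples in every genus at least four. We may take each $T_i$ to have distance at least four \cite{He}, so that $\G(M_i,T_i)$ is finite \cite{Jo}. Thus the question of Chen and Zou also has a negative answer.

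Theorem \ref{thm:FS} is used throughout and is not reproved. The use of a spare bubble in Section \ref{sect:bubble} is modeled on Scharlemann's proof of the stable Powell conjecture \cite{Sc2}. Lemma \ref{lemma:contract} is proved by Bachman's method \cite{Ba}. The argument for Theorem \ref{thm:length}(1) is that of \cite[Section 3]{CZ}, and is included to complete the dichotomy. We do not determine the relations among the moves when a summand is weakly reducible, and we say nothing about Goeritz groups of irreducible manifolds.

\section{One extra bubble}\label{sect:bubble}

In this section $M$, $T$ and the aligned set $E$ are arbitrary. Write $\approx$ for the equivalence relation generated by equivalences and bubble moves. Automorphisms respect $\approx$, so
\[
H_E=\{\phi\in\G:\phi(E)\approx E\}
\]
is a subgroup of $\G$. The first lemma is the rule for splitting a lens, from \cite[Section 2]{FS1}; see also \cite{Zu}. It holds equally with $A$ and $B$ exchanged.

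\begin{lemma}\label{lemma:lantern}
Let $a\subset A$ and $b,z\subset B$ be disjoint disks. Let $Y\subset T$ be a tripod with one end on each of their boundaries, and otherwise disjoint from them. Let $z'$ be the band sum of $b$ and $z$ along the corresponding two legs. Taking all bridges in $Y$, the twist $\eta(a,z')$ is the product in $\G$, in some order, of $\eta(a,b)$ and $\eta(a,z)$.
\end{lemma}

\begin{proof}
A regular neighborhood $N$ of $Y\cup a\cup b\cup z$ is a ball that meets $T$ in a four-holed sphere. Let $\Delta_b,\Delta_z,\Delta'$ be the curves $\Delta$ of \eqref{eq:dehn} for the three eyeglasses. The boundary circles of $N\cap T$ are parallel to $\bdd a,\bdd b,\bdd z,\Delta'$. The lantern relation says that
$\tau_{\Delta_b}\tau_{\Delta_z}\tau_{z'}=\tau_a\tau_b\tau_z\tau_{\Delta'}$,
possibly with the first two factors interchanged. Boundary twists are central, so
\[
(\tau_{\Delta_b}\tau_a^{-1}\tau_b^{-1})(\tau_{\Delta_z}\tau_a^{-1}\tau_z^{-1})=\tau_{\Delta'}\tau_a^{-1}\tau_{z'}^{-1}.
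\]
Thus the two automorphisms in question are supported in $N$ and agree on $N\cap T$, up to isotopy rel boundary. Now $N\cap A$ and $N\cap B$ are handlebodies, and a diffeomorphism of a handlebody that fixes the boundary is isotopic to the identity rel boundary.
\end{proof}

\begin{lemma}\label{lemma:dual}
Let $\eta=\eta(a,z,\gamma)$ be a twist at $E$. Suppose some disk $z^*\subset A$ is disjoint from $E\cup a\cup\gamma$, and $\bdd z^*$ crosses $\bdd z$ exactly once. Then $\eta\in H_E$.
\end{lemma}

\begin{proof}
A thin neighborhood $\beta$ of $z\cup z^*$ is a bubble that misses $E\cup a$ and meets $\gamma$ in a terminal segment. Do the bubble move along the part of $\gamma$ between $\beta$ and the nearest point of $\gamma\cap E$. This removes that point and creates no new intersections with the eyeglass or with $z^*$. Repeating with ever thinner neighborhoods, we reach a set $E^*\approx E$ that misses the whole eyeglass. Then $\eta(E)\approx\eta(E^*)\approx E^*\approx E$.
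\end{proof}

\begin{prop}\label{prop:spare}
Let $\eta=\eta(a,b,\gamma)$ be a twist at $E$, and let $\beta$ be a bubble disjoint from $E$ and from the eyeglass. Suppose an arc in $T-E$, with interior disjoint from $\beta$ and the eyeglass, joins $\beta$ to the segment of $\gamma-E$ that ends on $\bdd b$. Then $\eta\in H_E$.
\end{prop}

\begin{proof}
Extend the arc inside $\beta$ to $\bdd z_B$, avoiding $\bdd z_A$. Together with $\gamma$ it forms a tripod as in Lemma \ref{lemma:lantern}, with $z=z_B$. The legs that end on $b$ and $z_B$ miss $E$, so the band sum $z'$ misses $E$. The tripod and $b$ miss $z_A$, so $\bdd z'$, like $\bdd z_B$, crosses $\bdd z_A$ exactly once. Lemma \ref{lemma:dual}, with $z^*=z_A$, puts both $\eta(a,z_B)$ and $\eta(a,z')$ in $H_E$. By Lemma \ref{lemma:lantern}, $\eta$ lies in the group they generate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
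Let $\beta$ be the small ball in which $T$ is stabilized, centered at $p\in T$. Suppose $F_0,F_1$ miss $\beta$ and are equivalent with respect to $T$. Put the equivalence $F_s$ in general position, so that the circles $F_s\cap T$ pass over $p$ finitely often and transversally. We may shrink $\beta$ as much as we like. Each passage is then a bubble move for $T^+$, and between passages the isotopy is an equivalence for $T^+$. So each equivalence class for $T$ determines a single $\approx$-class for $T^+$.

By Theorem \ref{thm:FS}, it is enough to show that this class is unchanged by a bubble move or twist $F\to F'$ for $T$. We are free to move $F$, $F'$ and the data of the move by an ambient isotopy preserving $T$, and so to bring any chosen point of $T$ to $p$.

For a bubble move, choose a point away from $F$, the bubble and the arc. The move is then also a bubble move for $T^+$. For a twist, choose a point beside the bridge and close to $\bdd b$. The twist can be taken to be supported away from $\beta$, so it is also a twist for $T^+$, and Proposition \ref{prop:spare} applies.
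\end{proof}

\section{A twist that bubbles cannot imitate}\label{sect:example}

We first record how a twist $\eta=\eta(a,b,\gamma)$ acts on the homology of the preimage $\wt T$ of $T$ in the universal cover $\wt M$. An eyeglass is contractible, so its preimage is a disjoint union of eyeglasses $(\tilde a,\tilde b,\tilde\gamma)$. Let $\tilde\eta$ be the lift of $\eta$ supported near these. Orient the curves so that $[\Delta]=[\bdd a]+[\bdd b]$. Then \eqref{eq:dehn} gives, for $\zeta\in H_1(\wt T)$,
\begin{equation}\label{eq:PL}
\tilde\eta_*\zeta=\zeta\pm\sum\big((\zeta\cdot\bdd\tilde a)[\bdd\tilde b]+(\zeta\cdot\bdd\tilde b)[\bdd\tilde a]\big),
\end{equation}
where the sum is over the lifted eyeglasses.

The example below was suggested by the behavior of transvections over a free product of rings \cite{Be}. If $\ep^2=0$ in one factor and $s$ lies in the other, the unit $1+\ep s\ep$ need not be a product of units of the factors. In this section a disk and its boundary get the same name.

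Give the $3$-torus its cubical cell structure, with one vertex and edges $x,y,t$. Let $A_1$ be a neighborhood of the $1$-skeleton, with meridians $a_x,a_y,a_t$ dual to the edges. The three faces meet $T_1=\bdd A_1$ in curves $b_{xy},b_{xt},b_{yt}$. The two faces incident to $t$ divide a neighborhood of $t$ into four quadrants. Let $\ell\subset T_1$ run parallel to $t$ in one of them. It crosses $a_t$ and $b_{xy}$ once each, and misses the other four curves.

Let $b_0$ be the image of $b_{xy}$ under a Dehn twist along $\ell$. Attach to $A_1$ a handlebody with meridians $b_0,b_{xt},b_{yt}$, and call the result $M_1$. For a suitable quadrant and direction of twisting, these meridians spell
\[
xyx^{-1}y^{-1}t,\qquad xtx^{-1}t^{-1},\qquad yty^{-1}t^{-1}.
\]
The curves $b_0$ and $a_t$ cross once, so they define a bubble $\beta_0$. The curves $a_y$ and $b_{xt}$ are disjoint. Choose a bridge $\gamma_0$ between them.

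At a point of $\gamma_0$ away from the six meridians, form the connected sum with the genus one splitting of $S^1\times S^2$. The latter has parallel meridians $a_s,b_s$ and fundamental group $\langle s\rangle$. We obtain a genus four splitting $(M,T)$, with $\pi=\pi_1M=\pi_1M_1*\langle s\rangle$, and an essential summing sphere $E$ disjoint from $\beta_0$. Reroute $\gamma_0$ through the new summand, once around $s$, to get a bridge $\gamma$. Put $\eta=\eta(a_y,b_{xt},\gamma)$. The aligned sphere $\eta(E)$ is isotopic to $E$ and disjoint from the bubble $\eta(\beta_0)$. We will show that $\eta(E)\not\approx E$.

Let $\F_4=\F_2(\omega)$ and $\ep=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Define $\rho:\pi\to SL_2(\F_4)$ by
\[
\rho(x)=1+\ep,\qquad\rho(y)=\rho(t)=1,\qquad\rho(s)=\begin{pmatrix}1&0\\ \omega&1\end{pmatrix},
\]
and put $U=\rho(\pi)$. The product of the involutions $\rho(x)$ and $\rho(s)$ has trace $\omega$, hence order five. So $U$ is dihedral of order ten. Since $1+\ep$ and $1+\omega\ep$ generate a group of order four,
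\begin{equation}\label{eq:notinU}
1+\omega\ep\notin U.
\end{equation}

Let $\mathcal A,\mathcal B\subset H_1(\wt T;\F_2)$ consist of the classes that vanish in the preimages of $A$ and $B$ respectively. As $\F_2\pi$-modules, each is generated by lifts of the four corresponding meridians. For $p\in\mathcal B$ and $q\in\mathcal A$, define a $2\times2$ matrix
\[
\langle p,q\rangle=\sum_{g\in\pi}(p\cdot gq)\,\rho(g).
\]
It satisfies $\langle gp,hq\rangle=\rho(g)\langle p,q\rangle\rho(h)^{-1}$. On the standard lifts of the meridians, which we denote by the same letters, its values are the images under $\rho$ of the Fox derivatives of the relators:
\[
\begin{array}{c|cccc}
&a_x&a_y&a_t&a_s\\ \hline
b_0&0&\ep&1&0\\
b_{xt}&0&0&\ep&0\\
b_{yt}&0&0&0&0\\
b_s&0&0&0&0
\end{array}
\]
Because $\ep^2=0$, the identity
\begin{equation}\label{eq:rankone}
\langle p,q\rangle=\langle p,a_t\rangle\langle b_0,q\rangle
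\end{equation}
holds on these generators, and therefore for all $p$ and $q$.

Given a bubble $\beta$, lift its disks $z_A,z_B$ to a single lift of $\beta$. Then $\langle z_B,z_A\rangle=1$. By \eqref{eq:rankone}, $\langle z_B,a_t\rangle$ is invertible, with inverse $\langle b_0,z_A\rangle$. The coset
\[
I(\beta)=U\langle z_B,a_t\rangle\subset GL_2(\F_4)
\]
does not depend on the lift, and is unchanged by isotopies preserving $T$.

\begin{lemma}\label{lemma:invariant}
If bubbles $\beta,\beta'$ are both disjoint from a sphere $F$ isotopic to $E$, then $I(\beta)=I(\beta')$.
\end{lemma}

\begin{proof}
For any choice of lifts, \eqref{eq:rankone} gives
$\langle z_B,z'_A\rangle=\langle z_B,a_t\rangle\langle z'_B,a_t\rangle^{-1}$.
This is invertible, so it is nonzero, and $\beta,\beta'$ lie on the same side of $F$. Some component of the preimage of that side has stabilizer $\pi'$ equal to $\pi_1M_1$ or to $\langle s\rangle$. Choose both lifts in this component. Only elements of $\pi'$ then contribute to $\langle z_B,z'_A\rangle$. Now $\rho(\pi')=\{1,w\}$ for an involution $w$, so the value is one of $0,1,w,1+w$. Since $(1+w)^2=0$, it is $1$ or $w$, and these lie in $U$.
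\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
The bubble used in a bubble move is, after slight shrinking, disjoint from the sphere both before and after the move. An equivalence extends to an ambient isotopy preserving $T$, which carries bubbles along. So if $\eta(E)\approx E$, Lemma \ref{lemma:invariant} gives $I(\eta(\beta_0))=I(\beta_0)=U$.

The lift of $\gamma$ that starts on $a_y$ ends on $\kappa b_{xt}$, where $\kappa=\kappa_1s\kappa_2$ with $\kappa_1,\kappa_2\in\pi_1M_1$. Since $b_0$ misses $b_{xt}$, formula \eqref{eq:PL} gives
\[
\tilde\eta_*b_0=b_0+\sum_g(b_0\cdot ga_y)\,g\kappa b_{xt}.
\]
Each $\rho(\kappa_i)$ is $1$ or $1+\ep$, and is absorbed on multiplication by $\ep$. Therefore
\[
\langle\tilde\eta_*b_0,a_t\rangle=1+\langle b_0,a_y\rangle\rho(\kappa)\langle b_{xt},a_t\rangle=1+\ep\rho(s)\ep=1+\omega\ep .
\]
By \eqref{eq:notinU}, $I(\eta(\beta_0))\ne U$.
\end{proof}

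\section{A wall in the complex of weak reductions}\label{sect:wall}

From now on Assumption \ref{ass:sum} is in force. The plan is to turn each Haken sphere into a wall in an acyclic complex. A sequence of twists that leaves the sphere by type $+$ and first returns by type $-$ would give a loop crossing the wall just once.

\begin{lemma}\label{lemma:sides}
Let $F$ be a Haken sphere and $c=F\cap T$.
\begin{enumerate}
\item Suppose essential disks $a\subset A$, $b\subset B$ have boundaries disjoint from each other and from $c$, and neither boundary is parallel to $c$. Then the boundaries lie on opposite sides of $c$.
\item The circle of any other Haken sphere cannot be made disjoint from $c$.
\item Every twist at $F$ either fixes $F$ or has type $+$ or $-$.
\item No bubble is disjoint from $F$, and $F$ is obtained from $E$ by twists.
\end{enumerate}
\end{lemma}

\begin{proof}
For $F=E$, statement (1) follows from strong irreducibility: if the boundaries were both on side $i$, they would bound disjoint essential disks for $T_i$. No bubble misses $E$, since a stabilized splitting is either weakly reducible or the genus one splitting of $S^3$. Both properties pass to the image of $E$ under any automorphism. So no bubble move can occur in a sequence from $E$ to $F$ given by Theorem \ref{thm:FS}. This proves (1) and (4) for all $F$.

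For (2), apply (1) to the two halves of the other sphere, pushed slightly apart. For (3), a twist fixes the boundaries of its lenses, so it fixes $F$ if one of them is parallel to $c$. Otherwise (1) applies.
\end{proof}

Let $\D$ be the disk complex of $T$. Its vertices are the isotopy classes of essential disks in $A$ and of essential disks in $B$. A set of vertices spans a simplex if their boundaries can be made pairwise disjoint. The subcomplexes $\D_A,\D_B$ spanned by the disks on one side are contractible, by a theorem of McCullough \cite{Mc}. The next lemma is in the spirit of \cite[Section 3]{Ba}; we give a direct proof.

\begin{lemma}\label{lemma:contract}
$\D$ is contractible.
\end{lemma}

\begin{proof}
We use the following standard fact. If an essential sphere is transverse to $T$, then some circle of intersection is essential in $T$ and bounds a disk in $A$ or $B$. Indeed, an innermost circle that is inessential in $T$ can be removed by an isotopy, and the sphere cannot be isotoped into a handlebody.

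Let $L\subset\D$ be a finite subcomplex. We show that its inclusion is null-homotopic. Choose disks $D_v$ representing the vertices of $L$, and ball neighborhoods $N_v$, so that adjacent vertices have disjoint balls. Let $E\times[0,1]$ be a collar of $E$ so thin that each $N_v$ has an interior point outside it. Choose a vector field $X_v$, supported in the interior of $N_v$, whose flow carries $D_v$ off the collar for all times $\ge1/2$. A flow that contracts $D_v$ quickly toward such a point will do.

Write points of $L$ as $x=\sum x_vv$. For a point $y=(x,r)$ of the cone $CL=L\times[0,1]/L\times\{0\}$, let $f_y$ be the time-one map of
\[
r\sum_v\frac{x_v}{\max_w x_w}\,X_v .
\]
The nonzero terms have disjoint supports, and $f_y$ varies continuously with $y$. Identify $L$ with $L\times\{1\}$. On the open set $V_v\subset L$ where $x_v>\frac12\max_wx_w$, the disk $f_x(D_v)$ misses the collar.

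For each $y$ there is a level $u$ such that $f_y^{-1}(E\times\{u\})$ is transverse to $T$. This sphere contains the boundary of a vertex of $\D$. Transversality and the isotopy class of that curve persist under small changes of $y$ and $u$. So $CL$ has a finite open cover $\{O_j\}$, with {\em distinct} levels $u_j$ and vertices $d_j$, such that for all $y\in O_j$ the curve $\bdd d_j$ is isotopic to a component of $T\cap f_y^{-1}(E\times\{u_j\})$. Distinct levels are disjoint, so the $d_j$ with $y\in O_j$ span a simplex. A partition of unity $\{\psi_j\}$ subordinate to the cover now defines a map $\Psi=\sum\psi_jd_j:CL\to\D$.

In the same way, a partition of unity subordinate to $\{V_v\}$ defines a map $m:L\to L$, linearly homotopic to the identity. If $x\in V_v\cap O_j$, then $D_v$ misses $f_x^{-1}(E\times\{u_j\})$, so $v$ is adjacent or equal to $d_j$. Hence $m(x)$ and $\Psi(x)$ lie in a common simplex. The inclusion of $L$ is therefore homotopic to $\Psi|L$, which extends over the cone.
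\end{proof}

Let $\W\subset\D$ be the set of points halfway between $\D_A$ and $\D_B$. It has a cell $\sigma\times\sigma'$ for each pair of nonempty simplices $\sigma\subset\D_A$, $\sigma'\subset\D_B$ that together span a simplex. Its vertices are the weakly reducing pairs $(a,b)$, and an edge changes one member of a pair. Since $\W$ divides $\D$ into two parts that deformation retract to $\D_A$ and $\D_B$, Lemma \ref{lemma:contract} and the Mayer--Vietoris sequence give
\begin{equation}\label{eq:H1}
H^1(\W;\mathbb Z)=0.
\end{equation}

Fix a Haken sphere $F$ with circle $c$. For a vertex $d$ of $\D$ whose boundary can be made disjoint from $c$, put $h(d)=0$ if $\bdd d$ is parallel to $c$. Otherwise put $h(d)=1$ or $-1$ according as $\bdd d$ lies on side $1$ or side $2$. Where it makes sense, put $\varphi(a,b)=h(a)-h(b)$.

Call a cell of $\W$ {\em special} if one of the disks defining it has boundary $c$. Then $\varphi$ is defined on every vertex of a special cell. Define a cellular $1$-cochain $\xi$ to equal $\delta\varphi$ on special edges and $0$ on all others.

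\begin{lemma}\label{lemma:cocycle}
$\xi$ is a cocycle.
\end{lemma}

\begin{proof}
A $2$-cell that is not special has no special edges. So consider a special $2$-cell. It suffices to show that $\xi=\delta\varphi$ on its whole boundary, that is, that $\delta\varphi$ vanishes on each of its non-special edges. Such an edge runs, say, from $(a,b)$ to $(a',b)$, with $h(a),h(a'),h(b)$ all nonzero. Lemma \ref{lemma:sides}(1) gives $h(a)=-h(b)=h(a')$, as required.
\end{proof}

Let $\Gamma$ be the bipartite graph with a vertex for each $\sim_+$-class and each $\sim_-$-class, and an edge for each Haken sphere, joining its two classes. Theorem \ref{thm:tree} is a restatement of the following.

\begin{prop}\label{prop:tree}
$\Gamma$ is a tree.
\end{prop}

\begin{proof}
It is connected by Lemma \ref{lemma:sides}(3) and (4). Suppose the edge $F$ lies on an embedded cycle. Follow the cycle, starting through the $\sim_+$-class of $F$, and join consecutive spheres by twists of the appropriate type. Only the first and last classes contain $F$. After deleting an initial and a final segment, we have Haken spheres
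\[
F=F_0,F_1,\dots,F_m=F,\qquad F_j\ne F\text{ for }0<j<m,
\]
where $F_j$ is obtained from $F_{j-1}$ by a twist of type $+$ or $-$, with lenses $a_j,b_j$. The first twist has type $+$ and the last has type $-$.

Write $F_j^A,F_j^B$ for the two halves of $F_j$. The lenses $a_j,b_j$ miss both $F_{j-1}$ and $F_j$, so
\[
(F_{j-1}^A,F_{j-1}^B),\ (a_j,F_{j-1}^B),\ (a_j,b_j),\ (a_j,F_j^B),\ (F_j^A,F_j^B)
\]
is an edge path in $\W$. These paths combine into a loop.

No lens has boundary $c$. For its boundary is disjoint from $F_j\cap T$ and not parallel to it, and this is impossible for $c$ by Lemma \ref{lemma:sides}(2). So the only special edges of the loop are the first two and the last two. The value of $\xi$ on the loop is therefore
\[
\varphi(a_1,b_1)-\varphi(a_m,b_m)=2-(-2)\neq0 .
\]
This contradicts \eqref{eq:H1} and Lemma \ref{lemma:cocycle}.
\end{proof}

\section{Long bridges and the Goeritz group}\label{sect:long}

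If $\phi\in\G^0$, a twist at $\phi(E)$ is the conjugate by $\phi$ of a twist at $E$ with the same type and length. Induction gives:

\begin{lemma}\label{lemma:pullback}
If a sequence of $k$ twists carries $E$ to $F$, then $F=\eta_1\cdots\eta_k(E)$, where the $\eta_j$ are twists at $E$ with the same types and lengths as those in the sequence. \qed
\end{lemma}

So $\G^0$ acts on the tree $\Gamma$ transitively on edges, preserving the two kinds of vertex. The edge $E$ has stabilizer $\G_E$, and its two ends have stabilizers $\G_+$ and $\G_-$. By \cite[I.4.1]{Se},
\begin{equation}\label{eq:amalgam}
\G^0=\G_+*_{\G_E}\G_- .
\end{equation}
This is the first assertion of Theorem \ref{thm:goeritz}. We now filter $\G_+$ by how far its elements move homology classes in the universal cover.

The preimage of $E$ cuts $\wt M$ into pieces indexed by the vertices of a tree $\Theta$. Color a vertex $1$ or $2$ according to the side of $E$ that its piece covers. The group $\pi_1M$ acts on $\Theta$ with trivial edge stabilizers. The preimage $\wt A$ of $A$ is cut along disks into connected pieces $\wt A_v$, so
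\[
\Lambda=H_1(\wt A;\mathbb Z)=\bigoplus_v\Lambda_v,\qquad\Lambda_v=H_1(\wt A_v;\mathbb Z).
\]

Let $P$ be the group of automorphisms of $\Lambda$ that permute the summands according to some color-preserving automorphism of $\Theta$. Let $K_n$ consist of the maps $1+\nu:\Lambda\to\Lambda$ such that
\begin{itemize}
\item $\nu(\Lambda_v)=0$ if $v$ has color $2$, and
\item if $v$ has color $1$, then $\nu(\Lambda_v)$ lies in the sum of the $\Lambda_w$ with $w$ of color $2$ and $d(v,w)\le n$.
\end{itemize}
The product of two such maps $\nu$ is zero, so $K_n$ is an abelian group. It is normalized by $P$, and $P\cap K_m$ is trivial for every $m$. Hence $PK_n$ is a group, and
\begin{equation}\label{eq:PK}
PK_n\cap K_m=K_n\qquad(m\ge n).
\end{equation}

Deck transformations act by elements of $P$. We can therefore define a subgroup $\G_+^n\subset\G_+$, consisting of the elements whose lifts act on $\Lambda$ by elements of $PK_n$. It contains $\G_E$.

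Let $\eta=\eta(a,b,\gamma)$ be a twist of type $+$ at $E$. The map $H_1(\wt T)\to\Lambda$ is onto and kills each $\bdd\tilde a$. So by \eqref{eq:PL}, $\tilde\eta$ acts on $\Lambda$ as $1+\nu$, where
\begin{equation}\label{eq:nu}
\nu(\zeta)=\pm\sum(\zeta\cdot\tilde a)[\bdd\tilde b].
\end{equation}
Each $\tilde a$ lies in a piece of color $1$, and the corresponding $\tilde b$ lies in a piece of color $2$, at distance at most the length of $\eta$. Thus $\G_+^n$ contains all twists of type $+$ and length at most $n$, and $\G_+=\bigcup_n\G^n_+$.

\begin{lemma}\label{lemma:long}
If $g_1,g_2\ge2$, then for every $n$ some twist of type $+$ at $E$ lies outside $\G_+^n$.
\end{lemma}

\begin{proof}
Take a complete meridian system for $A_1$. One of the dual generators is nontrivial in $\pi_1M_1$. Since $g_1\ge2$, we can let $a$ be a disk of the system dual to a different generator. Then $T_1-\bdd a$ contains a loop $u_1$ that is nontrivial in $\pi_1M_1$. In the same way, choose a nonseparating disk $b\subset B_2$ and a loop $u_2\subset T_2-\bdd b$ that is nontrivial in $\pi_1M_2$. Regard the disks and loops as lying on the two sides of $E$, with the loops based on $E\cap T$.

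Take a path in $T$, with interior disjoint from the lenses, that runs on side $1$ from $\bdd a$ to the base point, then around $(u_2u_1)^n$, then on side $2$ to $\bdd b$. Remove its double points one at a time, by pushing a strand back along the initial segment and over the lens $a$. This does not change the homotopy class in $M$, and the result is an embedded bridge $\gamma$. A lift $(\tilde a,\tilde b,\tilde\gamma)$ of the eyeglass has its lenses in pieces $v$ and $w$ with $d(v,w)=2n+1$. No other lift has its lenses in these two pieces, since only the identity of $\pi_1M$ fixes both $v$ and $w$. By \eqref{eq:nu}, for $\zeta\in\Lambda_v$ the $\Lambda_w$-component of $\nu(\zeta)$ is
\[
\pm(\zeta\cdot\tilde a)[\bdd\tilde b].
\]
By \eqref{eq:PK}, it suffices to show that this can be nonzero.

The piece $\wt A_v$ deformation retracts to the Cayley graph of $\pi_1M_1$ on the generators dual to the meridian system. Suppose $\tilde a$ separates $\wt A_v$. Then so do all its translates in $\wt A_v$, and no embedded cycle in the Cayley graph uses the generator dual to $a$. That generator would span an infinite cyclic free factor of $\pi_1M_1$, which is impossible for a closed orientable irreducible manifold. So $\zeta\cdot\tilde a=1$ for some $\zeta\in\Lambda_v$.

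Suppose next that $\bdd\tilde b$ bounds a $2$-chain in $\wt A_w$. With $\tilde b$, this chain forms a $2$-cycle in the universal cover of $M_2$. Its image in $M_2$ has intersection number $\pm1$ with a loop in $B_2$ that crosses $b$ once. But that cover has $H_2\cong\pi_2(M_2)=0$, by the sphere theorem. So $[\bdd\tilde b]\ne0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:length}(2) and \ref{thm:goeritz}(2)]
Let $H_n$ be the group generated by $\G_+^n$ and $\G_-$. Since $\G_E\subset\G_+^n$, the normal form in the amalgam \eqref{eq:amalgam} gives $H_n\cap\G_+=\G_+^n$. By Lemma \ref{lemma:long}, there is a twist $\eta$ at $E$ with $\eta\notin H_n$.

On the other hand, $H_n$ contains $\G_E$ and every twist at $E$ of length at most $n$. If twists of length at most $n$ carried $E$ to $\eta(E)$, Lemma \ref{lemma:pullback} would give $\eta\in H_n$. This proves Theorem \ref{thm:length}(2).

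If $H\subset\G$ is finitely generated, then so is $H\cap\G^0$. The $H_n$ increase and their union is $\G^0$, so $H\cap\G^0\subset H_n$ for some $n$. Hence $H$ omits an eyeglass twist.
\end{proof}

\section{Return to genus one}\label{sect:genusone}

It remains to treat the case in which one summand, say $T_2$, is a torus. Lemma \ref{lemma:long} fails here, because a bridge that avoids the lens on side $2$ has no room to go around $M_2$.

\begin{proof}[Proof of Theorem \ref{thm:length}(1)]
By Lemma \ref{lemma:sides}, it suffices to join $F$ to $\eta(F)$ by twists of length one, when $\eta=\eta(a,b,\gamma)$ has type $+$ at $F$. Type $-$ is symmetric.

Side $2$ of $F$ meets $T$ in a once-punctured torus. We may take this to be a thin neighborhood of $\bdd b\cup\lambda$, where $\lambda$ is an arc that joins the two sides of $\bdd b$ and misses $\bdd a$ and the ends of $\gamma$. We induct on $|\gamma\cap\lambda|$. If it is zero, $\eta$ has length one.

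Otherwise let $\gamma_1$ be the segment of $\gamma$ from $\bdd a$ to its first intersection with $\lambda$. Form a bridge $\gamma'$ by following $\gamma_1$ almost to its end and then running parallel to $\lambda$ until $\bdd b$ is reached. It misses $\lambda$, so $\eta(a,b,\gamma')$ has length one at $F$. By \eqref{eq:dehn}, this twist or its inverse carries $\lambda$, up to sliding its ends along $\bdd b$, to the arc $\lambda'$ obtained by pushing $\lambda$ along $\gamma_1$ and over the lens $a$. Let $F'$ be the corresponding image of $F$.

Then $\eta$ is a twist at $F'$, and $|\gamma\cap\lambda'|<|\gamma\cap\lambda|$. By induction, twists of length one join $F'$ to $\eta(F')$. A single such twist joins $F$ to $F'$, and its conjugate by $\eta$ joins $\eta(F)$ to $\eta(F')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:goeritz}(1)]
By Theorem \ref{thm:length}(1) and Lemma \ref{lemma:pullback}, $\G^0$ is generated by $\G_E$ and the twists of length one at $E$. Chen and Zou \cite[Section 1]{CZ} proved that if both $\G(M_i,T_i)$ are finitely generated, then so is the stabilizer in $\G$ of the circle $E\cap T$. Hence so is $\G_E$, which has index at most two in that stabilizer. We show that finitely many further generators give all twists of length one and type $+$. Type $-$ is again symmetric.

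Such a twist determines curves $\bdd a\subset T_1$ and $\bdd b\subset T_2$, each co-oriented toward the bridge. Up to conjugacy by $\G_E$, the twist depends only on the isotopy classes of these co-oriented curves in the closed surfaces. Indeed, the configuration in $T_i$ consists of the curve, the summing disk, and half of the bridge joining them. Two configurations with isotopic co-oriented curves are related by an isotopy of $(M_i,T_i)$ whose final map is the identity on the summing ball, and this final map defines an element of $\G_E$.

Fix complete meridian systems for $A_1$ and $B_2$. Let $H$ be generated by $\G_E$ and one twist for each pair of co-oriented disks from these systems. Then $H$ is finitely generated.

Hold a co-oriented $b$ fixed, and suppose that $a,a',a''\subset A_1$ have boundaries cobounding a pair of pants. Suppose the twists for both co-orientations of $a$ and of $a'$ lie in $H$. Lemma \ref{lemma:lantern}, with $a''$ viewed as a band sum of $a$ and $a'$, shows that the twist for the outward co-orientation of $a''$ lies in $H$. Viewing $a$ as a band sum of $a'$ and $a''$ gives the inward co-orientation.

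By the usual outermost arc induction, every essential disk in $A_1$ is an iterated band sum of copies of the chosen meridians. So $H$ contains the twists with arbitrary $a$ and with $b$ in the chosen system. The same argument in $B_2$ then allows arbitrary $b$. Thus $\G^0$, and with it $\G$, is finitely generated.
\end{proof}

\begin{thebibliography}{FS2}

\bibitem[Ba]{Ba} D. Bachman, Topological index theory for surfaces in 3-manifolds, {\em Geom. Topol.} {\bf 14} (2010), 585--609.

\bibitem[Be]{Be} G. Bergman, Modules over coproducts of rings, {\em Trans. Amer. Math. Soc.} {\bf 200} (1974), 1--32.

\bibitem[CG]{CG} A. Casson and C. Gordon, Reducing Heegaard splittings, {\em Topology Appl.} {\bf 27} (1987), 275--283.

\bibitem[CZ]{CZ} H. Chen and Y. Zou, Genus three Goeritz groups of connected sums of two lens spaces, {\em Pacific J. Math.} {\bf 338} (2025), no. 2; arXiv:2411.15471.

\bibitem[CK]{CK} S. Cho and Y. Koda, Disk complexes and genus two Heegaard splittings for non-prime 3-manifolds, arXiv:1305.6534.

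\bibitem[El]{El} A. Elzenaar, Kleinian groups with tunnel number one, arXiv:2611.28339.

\bibitem[FS1]{FS1} M. Freedman and M. Scharlemann, Powell moves and the Goeritz group, arXiv:1804.05909.

\bibitem[FS2]{FS2} M. Freedman and M. Scharlemann, Uniqueness in Haken's Theorem, {\em Michigan Math. J.} (2024); arXiv:2004.07385.

\bibitem[Go]{Go} C. Gordon, Problems, {\em Geom. Topol. Monogr.} {\bf 12} (2007), 401--411.

\bibitem[Ha]{Ha} W. Haken, Some results on surfaces in 3-manifolds, in {\em Studies in Modern Topology}, Math. Assoc. Amer., 1968, 39--98.

\bibitem[He]{He} J. Hempel, 3-manifolds as viewed from the curve complex, {\em Topology} {\bf 40} (2001), 631--657.

\bibitem[HS]{HS} S. Hensel and J. Schultens, Strong Haken via sphere complexes, arXiv:2102.09831.

\bibitem[Ig]{Ig} D. Iguchi, A proof of Powell's conjecture on the Goeritz group of $S^3$, arXiv:2605.21905.

\bibitem[Jo]{Jo} J. Johnson, Mapping class groups of medium distance Heegaard splittings, {\em Proc. Amer. Math. Soc.} {\bf 138} (2010), 4529--4535.

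\bibitem[Mc]{Mc} D. McCullough, Virtually geometrically finite mapping class groups of 3-manifolds, {\em J. Differential Geom.} {\bf 33} (1991), 1--65.

\bibitem[Sc1]{Sc1} M. Scharlemann, A strong Haken's theorem, arXiv:2003.08523.

\bibitem[Sc2]{Sc2} M. Scharlemann, Powell's Conjecture on the Goeritz group of $S^3$ is stably true, arXiv:2210.13629.

\bibitem[Se]{Se} J.-P. Serre, {\em Trees}, Springer, 1980.

\bibitem[Ta]{Ta} S. Taylor, Strong Haken via thin position, arXiv:2402.14077.

\bibitem[Zu]{Zu} A. Zupan, The Powell conjecture and reducing sphere complexes, {\em J. Lond. Math. Soc.} {\bf 101} (2020), 328--348.

\end{thebibliography}

\end{document}
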